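\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mass}{\mathcal{M}}
\newcommand{\Flux}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Nonlinear energy-Strichartz inequalities]{Energy-Strichartz inequalities for wave equations with an arbitrary defocusing nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

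\begin{document}
\begin{abstract}
We prove that defocusing nonlinear waves in $d\ge4$ space dimensions satisfy Strichartz inequalities in the energy space, with constants that do not depend on the nonlinearity. There is no restriction on its growth, nor on the size or the symmetry of the data. The estimates include the $L^4(\R^{1+5})$ inequality studied by Bez and Rogers, and the endpoint inequality in $L^{2d/(d-3)}_xL^2_t$. For $d=3$ we treat all powers $p\ge3$, with large time exponents.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge3$, and call a pair $(q,r)$ \emph{admissible} if
\[
2<q\le\infty,\qquad \frac1q+\frac dr=\frac{d-2}{2}.
\]
For such pairs, free waves on $\R^{1+d}$ obey the \emph{energy-Strichartz inequality} (see \cite{KeTa98})
\begin{equation}\label{eq:strichartz}
\norm{u}_{L^q_tL^r_x}^2\le C\,E(u),
\end{equation}
where $E(u)$ is the energy. For $d=5$ and $q=r=4$, Bez and Rogers \cite{BeRo13} found that the best constant is $\frac1{4\pi}$, and Negro \cite{Ne22} proved that their inequality is stable. One reason to study such constants is that they govern the largest Strichartz norm of \emph{small} solutions to nonlinear equations; see \cite{DuMeRo11} for the Schr\"odinger case. For large solutions, perturbation theory gives no bound of the form \eqref{eq:strichartz}.

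We consider the equation
\begin{equation}\label{eq:nlw}
u_{tt}-\Delta u+f(u)=0,\qquad E(u):=\int_{\R^d}\tfrac12u_t^2+\tfrac12\abs{\nabla u}^2+G(u)\,dx,
\end{equation}
where $f=G'$ and $G\in C^1(\R)$ is \emph{defocusing}, meaning that
\begin{equation}\label{eq:defocusing}
uf(u)\ge2G(u)\ge0\qquad\text{for all }u\in\R.
\end{equation}
This allows a Klein--Gordon mass, every power $\abs u^{p-1}u$ with $p\ge1$, and exponential or faster growth. Our main result is that \eqref{eq:strichartz} survives the addition of any such nonlinearity.

\begin{theorem}\label{thm:main}
Let $d\ge4$, assume \eqref{eq:defocusing}, and let $u$ solve \eqref{eq:nlw} on $I\times\R^d$. Then
\begin{equation}\label{eq:endpoint}
\norm{u}_{L^{2d/(d-3)}_xL^2_t}^2\le C(d)\,E(u).
\end{equation}
Moreover, \eqref{eq:strichartz} holds with $C=C(d,q)$ for all admissible pairs such that
\[
q\ge4\quad\text{if }d=4,5,\qquad\qquad q>2+\frac9{d-3}\quad\text{if }d\ge6.
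\]
The constants are independent of $G$ and $I$. In particular, $\norm{u}_{L^4(I\times\R^5)}^2\le C\,E(u)$ with an absolute constant $C$.
\end{theorem}

The time exponent $2$ in \eqref{eq:endpoint} cannot be lowered even for free waves, as sums of time translates show. In three dimensions the proof of Theorem~\ref{thm:main} breaks down, and a different argument gives the following.

\begin{theorem}\label{thm:three}
Let $d=3$ and $f(u)=\mu\abs u^{p-1}u$, with $p\ge3$ and $\mu\ge0$. There is $q_0=q_0(p)<\infty$ such that every $C^2$ solution to \eqref{eq:nlw} satisfies \eqref{eq:strichartz}, with $C=C(p,q)$, for all admissible pairs with $q>q_0$.
\end{theorem}

The classical spacetime estimates available under \eqref{eq:defocusing} come from the identity of Morawetz \cite{Mo68}, and they only control the solution near a chosen line. They bound $\iint u^2\abs x^{-3}$ for $d\ge4$, and $\int u(t,0)^2\,dt$ for $d=3$. Inequality \eqref{eq:endpoint} says that the weight $\abs x^{-3}$ can be replaced by an arbitrary function in $L^{d/3}(\R^d)$. Unweighted bounds were deduced from the Morawetz estimate for radial solutions by Ginibre, Soffer and Velo \cite{GiSoVe92}. For the energy-critical power and general data, Bahouri and G\'erard \cite{BaGe99} and Nakanishi \cite{Na99} bounded the Strichartz norms by some function of the energy, and Tao \cite{Ta06} obtained the bound $C(1+E)^{CE^{105/2}}$ for $d=3$. These three works rest on the well-posedness theory in the energy space. No such theory is used here. Indeed our theorems cover supercritical equations, for which even global regularity can fail \cite{ShWeZh26}.

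To prove \eqref{eq:endpoint} we construct Morawetz weights by optimal transport. Brenier potentials were used as multipliers by Serre \cite{Se18}, for divergence-free \emph{positive} tensors. The stress tensor of a wave is not positive, and for this reason our weight must have a superharmonic Laplacian as well as being convex. We arrange this with a real analogue of the potential that Lelong and Skoda attach to a closed positive current \cite{Sk72}. The range $q\ge4$ for $d=4,5$ comes from the interaction Morawetz argument of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT04}. It was designed for the Schr\"odinger equation, and it applies to \eqref{eq:nlw} once time slices are replaced with null hyperplanes.

Theorem~\ref{thm:three} exploits the Lorentz boosts, which preserve the equation but not the energy. We combine the dilation identity of the critical theory \cite{Gr90,ShSt98} with an induction related to Bourgain's induction on energy \cite{Bo99}. Ours runs on the rest mass contained in a causal diamond, and this is halved at each step.

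Throughout, $I$ is a compact interval. A \emph{solution} is a real, compactly supported function $u\in C(I;H^2)\cap C^1(I;H^1)$ that satisfies \eqref{eq:nlw}, with $f(u)\in C(I;L^2)$. This justifies the integrations by parts in Section~\ref{sec:main}. By Fatou's lemma, the estimates pass to almost everywhere limits of solutions, and in Theorem~\ref{thm:main} the nonlinearity may vary along the sequence. Replacing $u$ with $u/\sqrt E$ and $G$ with $G(\sqrt E\,\cdot)/E$, \emph{we assume from now on that $E(u)=1$}.

The two theorems are proved in the next two sections. Three computations are deferred to the appendix.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
We begin with \eqref{eq:endpoint}. For a symmetric matrix $A$, let $\sigma_k(A)$ be the $k$-th elementary symmetric function of its eigenvalues. The main point is the following construction.

\begin{proposition}\label{prop:weight}
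Let $\varphi\in C^\infty(\R^d)$ satisfy $\nabla^2\varphi>0$ and $\abs{\nabla\varphi}\le2$. There is a convex $\psi\in C^\infty(\R^d)$ such that
\[
\abs{\nabla\psi}\le8\pi,\qquad\Delta\psi>0,\qquad-\Delta^2\psi=c_d\,\sigma_3(\nabla^2\varphi),
\]
where $c_d>0$ depends only on $d$.
\end{proposition}
\begin{proof}
Let $F\subset\R^d$ be a two-dimensional subspace, and write $x=(y,z)\in F^\perp\times F$. By strict convexity, $z\mapsto\nabla_z\varphi(y,z)$ is a diffeomorphism of $F$ onto the set $\Omega_F$ of those $\xi\in F$ for which $\varphi(y,z)-\xi\cdot z\to+\infty$ as $\abs z\to\infty$. Since $\varphi$ is $2$-Lipschitz, $\Omega_F$ does not depend on $y$ and has area at most $4\pi$. For $\xi\in\Omega_F$ let
\[
h_\xi(y):=\min_{z\in F}\big(\varphi(y,z)-\xi\cdot z\big).
\]
This function is smooth, convex and $2$-Lipschitz. Its Hessian is the Schur complement of $\nabla_z^2\varphi$ in $\nabla^2\varphi$, evaluated at the minimiser. Thus, for a unit vector $e\in F^\perp$,
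\[
\partial_e^2h_\xi=\frac{\det_{F\oplus\R e}\nabla^2\varphi}{\det_F\nabla^2\varphi},
\]
where $\det_W$ is the determinant of the restriction of a quadratic form to $W$. Define
\[
\psi_F(x):=\int_{\Omega_F}\big(h_\xi(y)-h_\xi(0)\big)\,d\xi,\qquad\psi:=\int\psi_F\,dF,
\]
with $dF$ the invariant probability measure on the Grassmannian. Then $\psi$ is convex and $8\pi$-Lipschitz. By Tonelli's theorem and the substitution $\xi=\nabla_z\varphi$, its distributional Laplacian is
\begin{equation}\label{eq:lap_psi}
\Delta\psi(x)=\int\!\!\int_F\Theta_F(x+z)\,dz\,dF,\qquad\Theta_F:=\sum_e\det\nolimits_{F\oplus\R e}\nabla^2\varphi,
\end{equation}
where $e$ runs over an orthonormal basis of $F^\perp$. By Lemma~\ref{lem:newton} in the appendix, the right-hand side is a positive multiple of the Newtonian potential of $\sigma_3(\nabla^2\varphi)$. This gives the remaining claims, smoothness following from elliptic regularity.
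\end{proof}

\begin{proof}[Proof of \eqref{eq:endpoint}]
With $\psi$ as above and $w:=\Delta\psi$, the Morawetz identity reads
\begin{equation}\label{eq:morawetz}
-\frac d{dt}\int u_t\Big(\nabla\psi\cdot\nabla u+\frac w2u\Big)dx=\int\nabla^2\psi(\nabla u,\nabla u)-\frac{\Delta w}4u^2+\frac w2\big(uf(u)-2G(u)\big)\,dx.
\end{equation}
All three terms on the right are nonnegative. To bound the integral on the left, test $-\Delta w\ge0$ against $u^2/w$, which gives $\norm{u\nabla\log w}_2\le2\norm{\nabla u}_2$. Therefore
\[
\norm{wu}_2^2=-\int\nabla\psi\cdot\big(u\nabla\log w+2\nabla u\big)\,wu\,dx\le32\pi\norm{\nabla u}_2\norm{wu}_2,
\]
so that $\norm{wu}_2\lesssim1$. Integrating \eqref{eq:morawetz} in time, we obtain
\begin{equation}\label{eq:sigma3}
\int_I\int_{\R^d}u^2\,\sigma_3(\nabla^2\varphi)\,dx\,dt\lesssim1
\end{equation}
for every $\varphi$ as in Proposition~\ref{prop:weight}.

Now let $g$ be a compactly supported probability density, and let $B$ be the unit ball. By the theorem of Brenier \cite{Br91}, there is a convex $1$-Lipschitz function $\varphi_0$ on $\R^d$ whose gradient pushes $g$ forward to the uniform distribution on $B$. By McCann \cite{Mc97}, the absolutely continuous part $A(x)$ of its Hessian satisfies $\det A=\abs Bg$ almost everywhere on $\{g>0\}$. Apply \eqref{eq:sigma3} to $\varphi=\varphi_0*\eta_\eps+\eps\sqrt{1+\abs x^2}$, where $\eta_\eps$ is a standard mollifier. As $\eps\to0$, $\nabla^2\varphi\to A$ almost everywhere. Since $\sigma_3(A)\ge(\det A)^{3/d}$ by the arithmetic-geometric mean inequality, Fatou's lemma yields $\iint u^2g^{3/d}\lesssim1$. This is \eqref{eq:endpoint}, by duality.
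\end{proof}

To pass to \eqref{eq:strichartz} we use an interpolation lemma, which will also serve for $d=3$.

\begin{lemma}\label{lem:interpolation}
Let $2<a\le\infty$, $\beta>0$ and $\norm A_{L^s(I)}\lesssim1$. Suppose that, for almost every $t\in I$ and all $\lambda\in2^\Z$, we can write $u(t)=v+w$ with $\norm v_2\lesssim\lambda^{-1}$ and $\norm w_a\lesssim A(t)\lambda^\beta$. If the pair given by
\[
q_0=s(1+\beta),\qquad\frac1{r_0}=\frac{\beta/2+1/a}{1+\beta}
\]
is admissible, then $\norm u_{L^q_tL^r_x}\lesssim1$ for all admissible pairs with $q>q_0$.
\end{lemma}
\begin{proof}
Real interpolation between $L^2$ and $L^a$ gives $\norm{u(t)}_{L^{r_0,\infty}}\lesssim A(t)^{1/(1+\beta)}$. Since also $\norm{u(t)}_{2d/(d-2)}\lesssim1$, for $q_0<q<\infty$ we have $\norm{u(t)}_r^q\lesssim\norm{u(t)}_{L^{r_0,\infty}}^{q_0}\lesssim A(t)^s$.
\end{proof}

For the rest of this section we extend $u$ to $\R^{1+d}$, using the free waves that have the same Cauchy data at the endpoints of $I$. These have energy at most $1$. Thus \eqref{eq:endpoint}, applied to each of the three pieces, holds on all of $\R^{1+d}$.

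Let $a=\frac{2d}{d-3}$ and $\beta=\frac12-\frac1a=\frac3{2d}$. Denote by $Q_\lambda$ the Littlewood--Paley projections \emph{in time}, and let $A(t):=\sup_\lambda\lambda^{-\beta}\norm{Q_\lambda u(t)}_a$. By Bernstein's inequality in $t$, and since $a\ge2$,
\[
\int A^a\,dt\lesssim\int\sum_\lambda\norm{Q_\lambda u(\cdot,x)}_{L^2_t}^a\,dx\lesssim\norm u_{L^a_xL^2_t}^a\lesssim1.
\]
Moreover, $\norm{Q_{\le\lambda}u(t)}_a\lesssim A(t)\lambda^\beta$, while $\norm{u(t)-Q_{\le\lambda}u(t)}_2\lesssim\lambda^{-1}\norm{u_t}_{L^\infty_tL^2_x}$. Lemma~\ref{lem:interpolation} applies with $s=a$ and the admissible pair $(q_0,r_0)=\big(\frac{2d+3}{d-3},\frac{4d+6}{2d-3}\big)$. This proves \eqref{eq:strichartz} for $q>2+\frac9{d-3}$.

It remains to improve the range when $d=4,5$. The next proposition gives $q=4$, directly for $d=5$ and through the embedding $\dot H^{1/2}(\R^4)\subset L^{8/3}(\R^4)$ for $d=4$. Interpolation with $q=\infty$ then completes the proof of Theorem~\ref{thm:main}.

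\begin{proposition}\label{prop:bilinear}
If $d=4$ or $d=5$, then $\norm{\abs{\nabla_x}^{\frac{5-d}2}(u^2)}_{L^2(\R^{1+d})}\lesssim1$.
\end{proposition}
\begin{proof}
Fix $\omega\in\SSS^{d-1}$, let $n=d-1$, and set
\[
v(t,s,y):=u\big(t,\,y+(t-s)\omega\big),\qquad s\in\R,\quad y\in\omega^\perp\cong\R^n.
\]
Thus $(s,y)$ labels a light ray, and $s$ a null hyperplane. In this proof $\nabla$ and $\Delta$ act on $y$. Take $t_1$ with $I\subset(-t_1,t_1)$, and define functions of $(s,y)$ by integrating over $\abs t\le t_1$:
\[
m:=\int v^2\,dt,\qquad\rho:=\int v_t^2\,dt,\qquad j:=-\int v_t\nabla v\,dt,\qquad S:=\int\nabla v\otimes\nabla v\,dt.
\]
They are compactly supported, and Section~\ref{sec:null} of the appendix shows that
\begin{equation}\label{eq:fluid}
\partial_s\rho+\dv j=b_0,\qquad\partial_sj+\dv S+\nabla\ell=b_1,\qquad\ell\ge-\tfrac14\Delta m+b_2,
\end{equation}
where
\begin{equation}\label{eq:fluid_bounds}
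\sup_s\int(\rho+\abs j)\,dy+\norm{b_0}_{L^1}+\norm{b_1}_{L^1}+\int\sup_{y'}\int\frac{\abs{b_2(s,y)}}{\abs{y-y'}}\,dy\,ds\lesssim1.
\end{equation}
Let $h(z):=\sqrt{\abs z^2+\eps^2}$ on $\R^n$. Then $\abs{\nabla h}\le1$, $\nabla^2h\ge0$, $\Delta h\le n/\abs z$, and
\[
K_\eps:=-\Delta^2h=\frac{(n-1)(n-3)}{h^3}+\frac{6(n-3)\eps^2}{h^5}+\frac{15\eps^4}{h^7}\ge0.
\]
We evaluate $h$ at $y-y'$, and a prime denotes evaluation at $(s,y')$. By \eqref{eq:fluid},
\[
\frac d{ds}\iint\rho'\,j\cdot\nabla h\,dy\,dy'=\iint\nabla^2h:(\rho'S-j'\otimes j)+\Delta h\,\rho'\ell+\nabla h\cdot(\rho'b_1+b_0'\,j)\,dy\,dy'.
\]
For every vector $e$ we have $(j\cdot e)^2\le\rho\,S(e,e)$, hence $\rho'S(e,e)+\rho S'(e,e)\ge2(j\cdot e)(j'\cdot e)$. After symmetrisation in $y,y'$, the first term on the right is therefore nonnegative. We integrate in $s$ and use \eqref{eq:fluid} and \eqref{eq:fluid_bounds}, to find
\begin{equation}\label{eq:interaction}
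\iiint K_\eps(y-y')\,\rho'\,m\,dy\,dy'\,ds\lesssim1.
\end{equation}
By monotone convergence we may now take $t_1=\infty$.

The linear Strichartz estimates show that $u,\nabla_{t,x}u\in L^4(\R^{1+d})$, so that $u^2\in H^1(\R^{1+d})$; we only use this qualitatively. Let $H(s,y):=\norm{\abs{\partial_t}^{1/2}(v^2)}_{L^2_t}$, which lies in $L^2$. On almost every ray $\sup_tv^2\le\sqrt{m\rho}$, whence
\[
H^2\le\norm{v^2}_{L^2_t}\norm{2vv_t}_{L^2_t}\le2m\rho,\qquad\text{and so}\qquad HH'\le m\rho'+m'\rho.
\]
Thus \eqref{eq:interaction} holds with $HH'$ in place of $\rho'm$. As $\eps\to0$, $K_\eps$ is a multiple of an approximate identity if $n=3$, and it tends to $3\abs z^{-3}$ if $n=4$. In both cases the limit has Fourier transform $c\abs\cdot^{4-d}$ with $c>0$. By the Cauchy--Schwarz inequality in $t$ and Plancherel's theorem,
\[
\int_{\R^{1+d}}\abs{\tau+\omega\cdot\xi}\,\abs{\xi-(\omega\cdot\xi)\omega}^{4-d}\,\abs{\widehat{u^2}(\tau,\xi)}^2\,d\tau\,d\xi\lesssim1.
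\]
The second factor is at least $\abs\xi^{4-d}$, and the average of the first over $\omega\in\SSS^{d-1}$ is at least $c\abs\xi$. The proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:three}}\label{sec:three}
In this section constants may depend on $p$, but not on $\mu$. Let $P_\lambda$ denote the Littlewood--Paley projections in space, and let
\[
\alpha_\lambda(t):=\lambda^{-1/2}\norm{P_\lambda u(t)}_\infty\lesssim1.
\]
We will show that the number of times and scales at which $u$ concentrates is at most polynomial in the reciprocal of the amplitude.

\begin{proposition}\label{prop:count}
There is $\gamma=\gamma(p)\ge2$ such that, for $0<\theta\le1$,
\[
\sum_{\lambda\in2^\Z}\lambda\,\abs{\{t\in I:\alpha_\lambda(t)>\theta\}}\lesssim\theta^{-\gamma}.
\]
\end{proposition}

This implies Theorem~\ref{thm:three}. Indeed, for $s=\gamma+1$ it gives $\sum_\lambda\lambda\int\alpha_\lambda^s\,dt\lesssim1$, so that $A:=\sup_\lambda\lambda^{1/s}\alpha_\lambda$ is bounded in $L^s(I)$. Lemma~\ref{lem:interpolation} then applies with $w=P_{\le\lambda}u(t)$, $a=\infty$ and $\beta=\frac12-\frac1s$.

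We need some Lorentzian notation. We write $z=(t,x)$ and $e_0=(1,0)$, and $\langle\cdot,\cdot\rangle$ is the Minkowski product with $\langle e_0,e_0\rangle=1$. The relation $X\le Y$ means that $Y-X$ lies in the closed forward light cone. Identifying vectors with derivations, the energy-momentum tensor is
\[
T(X,Y):=Xu\,Yu-\langle X,Y\rangle\big(\tfrac12u_t^2-\tfrac12\abs{\nabla u}^2-G(u)\big).
\]
By a \emph{surface} we mean a portion of the graph $t=\tau(x)$ of a $1$-Lipschitz function. The \emph{flux} of a vector field $X$ through it is $\int T(X,\partial_t+\nabla\tau\cdot\nabla)\,dx$. The flux is independent of the Lorentz frame, it is nonnegative if $X\ge0$, and it is conserved if $X$ is a Killing field. For $X=e_0$, conservation and the Sobolev inequality give
\begin{equation}\label{eq:trace}
\norm{u_\tau}_6\lesssim\norm{\nabla u_\tau}_2\le\sqrt2,\qquad\text{where }u_\tau(x):=u(\tau(x),x),
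\end{equation}
for every $1$-Lipschitz $\tau\colon\R^3\to I$.

A \emph{diamond} is a set $D(a,b):=\{z:a\le z\le b\}\subset I\times\R^3$, with $b-a$ future timelike. For a Killing field $X$, let $\Flux_D(X)$ be the flux through the lower boundary of $D$, or equivalently through the upper one. If $X\ge0$ on $D$, the flux of $X$ through any surface contained in $D$ is at most $\Flux_D(X)$. This follows from the divergence theorem on the part of $D$ below the graph. For constant $X$ we can write $\Flux_D(X)=\langle P_D,X\rangle$, with $P_D\ge0$.

\begin{definition}
The \emph{mass} of the diamond $D$ is $\Mass(D):=\langle P_D,P_D\rangle^{1/2}$.
\end{definition}

The mass is Lorentz invariant. It is the infimum of $\Flux_D$ over future unit timelike vectors, so it increases with $D$ and it is at most $E(u)=1$. In any frame,
\begin{equation}\label{eq:mass}
\min_{\abs\omega=1}\Flux_D\big((1,\omega)\big)\le\Mass(D),\qquad\Mass(D)^2\le2\,\Flux_D(e_0)\min_{\abs\omega\le1}\Flux_D\big((1,\omega)\big).
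\end{equation}
Our first step is that diamonds accumulating geometrically at a point cannot all be massive. We set $\kappa:=4(p+1)$.

\begin{lemma}\label{lem:cone}
Work in any Lorentz frame. Let $D$ be a diamond with $\Flux_D(e_0)=m>0$, and let $o=(t_o,x_o)\in D$. Let $D_j\subset D$ be diamonds, each contained in $\{z\le o\}$ or in $\{z\ge o\}$. Assume that $R_j/A\le\abs{t-t_o}\le R_j$ on $D_j$, where $A\ge1$ and $R_{j+1}\le R_j/2$. Then
\[
\sum_j\Mass(D_j)^\kappa\lesssim A^{\kappa/2}m^\kappa.
\]
\end{lemma}
\begin{proof}
By symmetry we may assume that $o=0$ and that all $D_j$ lie in its past. Let $\nu$ be the flux of $e_0$, regarded as a measure on the part of the backward light cone of $0$ that lies in $D$. Its total mass is at most $m$. Hence the numbers
\[
\delta_j:=\frac1m\int_{\abs t\le R_j}\frac{\abs t}{R_j}\,d\nu
\]
satisfy $\delta_j\le1$ and $\sum_j\delta_j\le2$. It suffices to prove that
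\begin{equation}\label{eq:cone_goal}
\Mass(D_j)^2\lesssim A\,m^2\,\delta_j^{1/(2p+2)}.
\end{equation}
Write $R=R_j$, $\delta=\delta_j$, $D_j=D(a,b)$ and $D':=D(a,0)\subset D$. After a rotation, $-a$ is a positive multiple of $(1,1-\eps,0,0)$, with $0<\eps\le1$. We distinguish two cases, according to how strongly $D'$ is boosted.

Suppose that $\eps\ge\sqrt\delta$. We apply Lemma~\ref{lem:dilation} of the appendix to $D'$. The unit vector $n$ in that lemma satisfies $n\le2\eps^{-1/2}e_0$, so $\Lambda\le4Rm\delta/\eps\le4Rm\sqrt\delta$. Also $\iint_{D'}G(u)\le Rm$. The lower boundary of $D_j$ is part of that of $D'$, and $-z\ge-b$ on it. Therefore $\Flux_{D_j}(-b)\lesssim Rm\,\delta^{1/(2p+2)}$. The time component of $-b$ is at least $R/A$, so \eqref{eq:cone_goal} follows from \eqref{eq:mass}.

Suppose that $\eps<\sqrt\delta$. Let $U:=-t+x_1$ and $V:=-t-x_1$. On $D'$ we have $0\le U\le\eps R$, $V\ge0$ and $U+V=2\abs t$. The field
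\[
X:=(V+\eps R)(\partial_t+\partial_1)+(\eps R-U)(\partial_t-\partial_1)=2\eps R\,\partial_t-2(x_1\partial_t+t\partial_1)
\]
is Killing. It satisfies $0\le X\le4(\abs t+\eps R)e_0$ on $D'$, and $X\ge\frac{2R}A(\partial_t+\partial_1)$ on $D_j$. Computing $\Flux_{D'}(X)$ on the upper boundary, we get
\[
\frac{2R}A\,\Flux_{D_j}(\partial_t+\partial_1)\le\Flux_{D'}(X)\le4Rm(\delta+\eps)\le8Rm\sqrt\delta.
\]
Again \eqref{eq:cone_goal} follows from \eqref{eq:mass}.
\end{proof}

Next we remove the assumption of geometric accumulation. For $0<\sigma\le1$, we say that diamonds $D_i=D(a_i,b_i)$, $1\le i\le N$, form a \emph{$\sigma$-chain} if
\[
a_{i+1}-b_i\ge\sigma(b_i-a_i)\quad\text{and}\quad a_{i+1}-b_i\ge\sigma(b_{i+1}-a_{i+1})\qquad\text{for }1\le i<N.
\]
The \emph{hull} of the chain is $D(a_1,b_N)$. These notions are Lorentz invariant, and a subfamily of a $\sigma$-chain is a $\sigma$-chain.

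\begin{proposition}\label{prop:chain}
There are $C_\star$ and $Q$, depending only on $p$, with the following property. If the $N$ diamonds of a $\sigma$-chain all have mass at least $\eta>0$, and the hull has mass $m$, then
\[
N\le C_\star\,\sigma^{-\kappa/2}(m/\eta)^Q.
\]
\end{proposition}
\begin{proof}
We argue by induction on $N$. Let $M=2\cdot4^L$, where $L=L(p)$ is fixed below. We will have $C_\star\ge M$, and $m\ge\eta$, so we may assume that $N\ge M$. Let $D$ be the hull, and pass to the frame in which $P_D=me_0$. The time interval $J_i$ of $D_i$ is at distance at least $\sigma\abs{J_i}$ from all the other ones.

Split the chain into $M$ \emph{blocks}, each made of at least $N/(2M)$ consecutive diamonds. Consider one block. Let $o_-$ and $o_+$ be the vertices of its hull, at times $t_-$ and $t_+$, and let $d_i:=\dist(J_i,\{t_-,t_+\})$. We call $D_i$ \emph{long} if $\abs{J_i}>d_i$, and \emph{short} otherwise.

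Except for the first and the last of the block, a long diamond satisfies $\sigma R_i/2\le d_i<R_i/2$, where $R_i:=d_i+\abs{J_i}$. As the $J_i$ are disjoint, the $R_i$ belonging to long diamonds with the same nearest endpoint differ by factors of at least $2$. By Lemma~\ref{lem:cone}, with $o=o_\pm$ and $A=2/\sigma$, the block contains at most
\begin{equation}\label{eq:long}
C_1\sigma^{-\kappa/2}(m/\eta)^\kappa
\end{equation}
long diamonds, where $C_1=C_1(p)\ge1$.

We sort the short diamonds of the block into \emph{groups}, according to the nearest endpoint and to the integer $l$ with $2^l\le d_i<2^{l+1}$. On the hull $H$ of such a group, $t$ is within $2^{l+2}$ of that endpoint, and at distance at least $2^l$ from both endpoints. Lemma~\ref{lem:cone} with $A=4$ gives, after enlarging $C_1$,
\begin{equation}\label{eq:short}
\sum_H\Mass(H)^\kappa\le C_1m^\kappa,
\end{equation}
the sum running over the groups of the block.

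We claim that in some block every group has $\Mass(H)\le m/2$. Otherwise, choose in each block a hull with $\Mass(H)>m/2$. The time interval of each of these $M$ hulls is separated from all the others by at least a third of its length. Let $S_0$ be the set of their initial times. Repeatedly keeping the most populated quarter, we find
\[
S_0\supset S_1\supset\dots\supset S_L,\qquad\#S_L\ge2,\qquad\diam S_{k+1}\le\tfrac14\diam S_k.
\]
Pick $t_o\in S_L$, and let $o$ be the lower vertex of the corresponding hull. The point of $S_k$ farthest from $t_o$ is at a distance $\varrho_k\in[\frac12\diam S_k,\diam S_k]$, so that $0<\varrho_{k+1}\le\varrho_k/2$. On the hull corresponding to that point, $\varrho_k/4\le\abs{t-t_o}\le4\varrho_k$. Lemma~\ref{lem:cone} with $A=16$ yields $L\,(m/2)^\kappa\lesssim m^\kappa$, which is false for large $L$. This fixes $L$ and proves the claim.

In the block given by the claim, we apply the inductive hypothesis to each group. For $Q\ge\kappa$, \eqref{eq:long} and \eqref{eq:short} give
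\[
\frac N{2M}\le\sigma^{-\kappa/2}\Big(C_1(m/\eta)^\kappa+C_\star\sum_H(\Mass(H)/\eta)^Q\Big)\le C_1\big(1+C_\star2^{\kappa-Q}\big)\,\sigma^{-\kappa/2}(m/\eta)^Q.
\]
The induction closes with the choice $C_\star=2^{Q-\kappa}=4MC_1$.
\end{proof}

It remains to connect concentration with mass. Let $0<\vartheta\le1$. A pair $(z,\varrho)$, with $z=(t,x)\in I\times\R^3$ and $\varrho>0$, is a \emph{$\vartheta$-bubble} if the function
\begin{equation}\label{eq:g}
g(x'):=\min\{\abs{u(t',x')}:t'\in I,\ \abs{t'-t}\le4\varrho\}
\end{equation}
has mean at least $\vartheta\varrho^{-1/2}$ on the ball $B(x,\varrho)$.

\begin{lemma}\label{lem:heavy}
There is an integer $K\lesssim\vartheta^{-6}$ such that, for every $\vartheta$-bubble $(z,\varrho)$, each of
\[
D(z-K\varrho e_0,\,z+2\varrho e_0),\qquad D(z-2\varrho e_0,\,z+K\varrho e_0)
\]
has mass $\gtrsim\vartheta^{14}$, provided that it is contained in $I\times\R^3$.
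\end{lemma}
\begin{proof}
We treat the first diamond, $D$. The scaling that preserves the energy only changes $\mu$, so we may assume that $z=0$ and $\varrho=1$. Let $K=6n+2$, with $n$ to be chosen. Let $k=(1,\omega)$ with $\abs\omega=1$, and let $Z:=[-1,1]\times B(0,1)$. For $0\le s\le3n$, the cylinder $Z-sk$ is contained in $D\cap\{\abs{t-\omega\cdot x}\le2\}$. On this set $\iint u^6\lesssim1$, by \eqref{eq:trace} applied to null hyperplanes truncated to $I$.

The cylinders $Z-3ik$, $1\le i\le n$, are disjoint. So on one of them the mean of $\abs u$ is $\lesssim n^{-1/6}$, which is at most $\vartheta/2$ for a suitable $n\sim\vartheta^{-6}$. On $Z$ the mean is at least $\vartheta$. Since $T(k,e_0)\ge\frac12(ku)^2$, we have $\int(ku)^2\,dx\le2\Flux_D(k)$ on every time slice of $D$. Hence
\[
\vartheta\lesssim\int_0^{3n}\int_{Z-sk}\abs{ku}\,dz\,ds\lesssim n\,\Flux_D(k)^{1/2}.
\]
We conclude by the first inequality in \eqref{eq:mass}.
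\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
For each $\lambda$, choose a maximal $\lambda^{-1}$-separated set of times $t\in I$ with $\alpha_\lambda(t)>\theta$. It suffices to bound the total number of pairs $(\lambda,t)$ so obtained by a constant times a power of $\theta^{-1}$.

Given such a pair, let $\varrho=c\theta/\lambda$ with $c\le\frac1{10}$ small, and define $g$ by \eqref{eq:g}. The energy bound on $u_t$ gives $\norm{\abs{u(t)}-g}_2\lesssim\varrho$. The kernel $k_\lambda$ of $P_\lambda$ satisfies $\abs{k_\lambda(x)}\lesssim\lambda^3(1+\lambda\abs x)^{-4}$. Therefore
\[
\norm{\abs{k_\lambda}*g}_\infty\ge\theta\lambda^{1/2}-C\varrho\lambda^{3/2}\ge\tfrac12\theta\lambda^{1/2}.
\]
Since $\varrho\le\lambda^{-1}$, it follows that $g$ has mean $\gtrsim\theta\lambda^{1/2}$ on some ball of radius $\varrho$. Thus each pair yields a $\vartheta$-bubble, with $\vartheta\sim\theta^{3/2}$. The radii lie in $c\theta2^\Z$, and two bubbles with the same radius $\varrho$ are at least $10\varrho$ apart in time.

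We order these bubbles by declaring that
\[
(z,\varrho)\prec(z',\varrho')\quad\iff\quad z+3\varrho e_0\le z'-3\varrho'e_0.
\]
The size of a finite partially ordered set is at most the product of the sizes of its largest antichain and of its largest totally ordered subset. So it suffices to bound both by powers of $\vartheta^{-1}$.

Let $\{(z_i,\varrho_i)\}$ be a finite antichain. The function $\tau(x):=\min_i(t_i+3\varrho_i+\abs{x-x_i})$ is $1$-Lipschitz, and $\abs{\tau(x_i)-t_i}\le3\varrho_i$ for all $i$. Both properties persist if we truncate $\tau$ so that it takes values in $I$. Then $\abs{u_\tau}$ has mean at least $\vartheta\varrho_i^{-1/2}$ on $B(x_i,\varrho_i)$. Balls of equal radius $\varrho$ are disjoint, because $10\varrho\le\abs{t_i-t_j}<\abs{x_i-x_j}+6\varrho$. Denoting by $u_\tau^*$ the uncentred maximal function, the size of the antichain is therefore bounded by a constant times
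\[
\sum_{\varrho\in c\theta2^\Z}\varrho^{-3}\,\abs{\{u_\tau^*\ge\vartheta\varrho^{-1/2}\}}\lesssim\vartheta^{-6}\norm{u_\tau^*}_6^6\lesssim\vartheta^{-6},
\]
where we used \eqref{eq:trace}.

Finally, consider a finite totally ordered family. After discarding its first and last members, all points $z_i\pm3\varrho_ie_0$ lie in $I\times\R^3$. Divide the rest into runs of $2K+1$ consecutive bubbles, ignoring the remainder. Each run extends from a point $a=z_i-3\varrho_ie_0$ to a point $b=z_{i+2K}+3\varrho_{i+2K}e_0$. Its smallest bubble $(z,\varrho)$ is preceded, or followed, by at least $K$ others in the run. So one of the two diamonds of Lemma~\ref{lem:heavy} is contained in $D(a+\varrho e_0,\,b-\varrho e_0)$. These diamonds, one for each run, form a $\sigma$-chain with $\sigma=1/(K+2)$. They have mass $\gtrsim\vartheta^{14}$, and their hull has mass at most $1$. By Proposition~\ref{prop:chain}, the family has $\lesssim K^{1+\kappa/2}\vartheta^{-14Q}$ members.
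\end{proof}

\begin{remark}\label{rem:final}
We do not claim that the ranges of $q$ are optimal. The diagonal exponent $q=r=\frac{2(d+1)}{d-2}$ is covered for $d=4,5$ only, and the value of $q_0$ that the proof gives in Theorem~\ref{thm:three} is very large. Theorem~\ref{thm:main} shows that the supremum of $\norm u_{L^4(I\times\R^5)}^2/E(u)$, over all defocusing $G$ and all nonzero solutions, is finite. We do not know whether it equals the Bez--Rogers constant $\frac1{4\pi}$.
\end{remark}

\appendix
\section{Computations with divergence-free tensors}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

\subsection{The Laplacian of the weight}
We use the notation of Proposition~\ref{prop:weight}, and we abbreviate $\sigma_3=\sigma_3(\nabla^2\varphi)$.

\begin{lemma}\label{lem:newton}
The right-hand side of \eqref{eq:lap_psi} equals $c\int_{\R^d}\abs z^{2-d}\sigma_3(x+z)\,dz$, where $c=c(d)>0$, and this integral converges.
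\end{lemma}
\begin{proof}
We may take $x=0$. In any orthonormal basis, $\sigma_3$ is the sum of the principal $3\times3$ minors of $\nabla^2\varphi$. Along each corresponding three-plane, such a minor is the Jacobian of an injective map with values in a ball of radius $2$. Hence
\begin{equation}\label{eq:growth}
\int_{\abs z\le R}\sigma_3\,dz\lesssim R^{d-3},
\end{equation}
which gives the convergence.

Let $N$ be the Newton tensor, that is, the gradient of $A\mapsto\sigma_4(A)$ evaluated at $\nabla^2\varphi$. It is the sum of the cofactor matrices of the principal $4\times4$ blocks, so it is divergence-free by the Piola identity; see also \cite{Re73}. For a unit vector $\omega$, the number $N(\omega,\omega)$ is $\sigma_3$ of the restriction of $\nabla^2\varphi$ to $\omega^\perp$. In particular $N\ge0$ and $\tr N=(d-3)\sigma_3$.

Complete $\omega$ to an orthonormal basis $\omega,e_2,\dots,e_d$. If $F$ is spanned by $\omega$ and a unit vector $e'\perp\omega$, then
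\[
\Theta_F=\sum_{i=2}^d\big(\textstyle\bigwedge^3\nabla^2\varphi\big)(\omega\wedge e'\wedge e_i,\ \omega\wedge e'\wedge e_i).
\]
This is a quadratic form in $e'$, so its mean over the unit sphere of $\omega^\perp$ is its mean over $e_2,\dots,e_d$. That mean is $\frac2{d-1}\big(\sigma_3-N(\omega,\omega)\big)$. Using polar coordinates in $F$, and writing $\omega=z/\abs z$, we obtain
\[
\int\!\!\int_F\Theta_F\,dz\,dF=c\int_{\R^d}\abs z^{2-d}\big(\sigma_3-N(\omega,\omega)\big)\,dz.
\]
Now test $\dv N=0$ against $\abs z^{2-d}z$, cut off smoothly at radius $R$. By \eqref{eq:growth} the cutoff contributes $O(R^{-1})$, and so
\[
(d-2)\int\abs z^{2-d}N(\omega,\omega)\,dz=\int\abs z^{2-d}\tr N\,dz=(d-3)\int\abs z^{2-d}\sigma_3\,dz.
\]
The lemma follows, since $1-\frac{d-3}{d-2}>0$.
\end{proof}

\subsection{Conservation laws on null hyperplanes}\label{sec:null}
We prove \eqref{eq:fluid} and \eqref{eq:fluid_bounds}. With $\chi=\mathbf 1_I(t)$, the extended solution satisfies
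\[
v_{tt}+2v_{ts}-\Delta v+\chi f(v)=0.
\]
Let $\mathcal L:=\frac12v_t^2+v_tv_s-\frac12\abs{\nabla v}^2-\chi G(v)$. Multiplying the equation by $v_t$, by $\nabla v$ and by $v$ gives
\begin{align*}
\partial_s(v_t^2)-\dv(v_t\nabla v)&=-\tfrac12\partial_t\big(v_t^2+\abs{\nabla v}^2\big)-\chi\,\partial_tG(v),\\
-\partial_s(v_t\nabla v)+\dv(\nabla v\otimes\nabla v)+\nabla\mathcal L&=\partial_t\big((v_t+v_s)\nabla v\big),\\
\mathcal L+\tfrac14\Delta(v^2)&=\tfrac12\partial_t\big((v_t+2v_s)v\big)+\tfrac12\chi\big(vf(v)-2G(v)\big).
\end{align*}
Integrating over $\abs t\le t_1$ and using \eqref{eq:defocusing}, we obtain \eqref{eq:fluid} with $\ell=\int\mathcal L\,dt$.

The terms $b_0$ and $b_1$ are controlled by the energy density at the times $\pm t_1$ and at the endpoints of $I$, so they are bounded in $L^1$. Next, $b_2=\frac12\big[(v_t+2v_s)v\big]_{-t_1}^{t_1}$. Since $n\ge3$, Hardy's inequality in $y$ gives
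\[
\sup_{y'}\int\frac{\abs{b_2(s,y)}}{\abs{y-y'}}\,dy\lesssim\sum_\pm\int\abs{\nabla_{t,s,y}v(\pm t_1,s,y)}^2\,dy,
\]
whose integral in $s$ is $\lesssim1$. Finally, $\int\!\!\int\frac12v_t^2+\frac12\abs{\nabla v}^2+\chi G(v)\,dt\,dy$ is the energy flux through the null hyperplane labelled by $s$. It is at most $1$ on each of the three time intervals on which $\chi$ is constant. This bounds $\int(\rho+\abs j)\,dy$.

\subsection{The dilation identity}
We use the notation of Section~\ref{sec:three}.

\begin{lemma}\label{lem:dilation}
Let $D=D(a,0)$, and let $n$ be the unit timelike vector in the direction of $-a$. Let $\Lambda$ be the flux of the field $\langle n,-z\rangle n$ through the upper boundary of $D$. Then the flux $\Phi$ of the field $-z$ through the lower boundary satisfies
\[
\Phi\lesssim\Lambda+\Lambda^{\frac1{p+1}}\Big(\iint_DG(u)\Big)^{\frac p{p+1}}.
\]
\end{lemma}
\begin{proof}
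The statement is Lorentz invariant, so we may take $a=-2Re_0$. Let $\bar u$ be the mean of $u(-\abs x,x)$ on the annulus $R/2<\abs x<R$, and let $w=u-\bar u$. For $\abs x\le R$, denote the boundary values by $w_+(x)=w(-\abs x,x)$ and $w_-(x)=w(\abs x-2R,x)$. They agree on the sphere $\Sigma=\{\abs x=R\}$. We have
\[
\Lambda=\int_{\abs x<R}\abs x\Big(\tfrac12\abs{\nabla w_+}^2+G(\bar u+w_+)\Big)dx.
\]
The trace and Poincar\'e inequalities on the annulus, and Jensen's inequality, give
\begin{equation}\label{eq:poincare}
\int_\Sigma w_+^2\lesssim\Lambda,\qquad G(\bar u)\,\abs D\lesssim\Lambda.
\end{equation}
The one-form $J(Y):=T(-z,Y)-w\,Yw$ satisfies
\[
\partial_tJ(\partial_t)-\sum_{i=1}^3\partial_iJ(\partial_i)=wf(u)-4G(u)\ge-\abs{\bar uf(u)},
\]
because $p\ge3$. Writing $\partial_r$ for the radial derivative, the divergence theorem on $D$ yields
\[
\Phi-\int w_-\partial_rw_-\,dx\le\int\abs x(\partial_rw_+)^2\,dx+\int w_+\partial_rw_+\,dx+\iint_D\abs{\bar uf(u)}.
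\]
Here $\int w_\pm\partial_rw_\pm\,dx=\frac12\int_\Sigma w_+^2-\int w_\pm^2\abs x^{-1}\,dx\lesssim\Lambda$, by \eqref{eq:poincare}. By H\"older's inequality, the last term is $\lesssim(G(\bar u)\abs D)^{\frac1{p+1}}\big(\iint_DG(u)\big)^{\frac p{p+1}}$, and we conclude using \eqref{eq:poincare} once more.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaGe99}
H.~Bahouri and P.~G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. \textbf{121} (1999), 131--175.

\bibitem{BeRo13}
N.~Bez and K.~M. Rogers, \emph{A sharp Strichartz estimate for the wave equation with data in the energy space}, J. Eur. Math. Soc. \textbf{15} (2013), 805--823.

\bibitem{Bo99}
J.~Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. \textbf{12} (1999), 145--171.

\bibitem{Br91}
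Y.~Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{CKSTT04}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{DuMeRo11}
T.~Duyckaerts, F.~Merle and S.~Roudenko, \emph{Maximizers for the Strichartz norm for small solutions of mass-critical NLS}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{10} (2011), 427--476.

\bibitem{GiSoVe92}
J.~Ginibre, A.~Soffer and G.~Velo, \emph{The global Cauchy problem for the critical nonlinear wave equation}, J. Funct. Anal. \textbf{110} (1992), 96--130.

\bibitem{Gr90}
M.~Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. \textbf{132} (1990), 485--509.

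\bibitem{KeTa98}
M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{Mc97}
R.~J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{Mo68}
C.~S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A \textbf{306} (1968), 291--296.

\bibitem{Na99}
K.~Nakanishi, \emph{Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power}, Internat. Math. Res. Notices (1999), 31--60.

\bibitem{Ne22}
G.~Negro, \emph{A sharpened energy-Strichartz inequality for the wave equation}, arXiv:2207.06350.

\bibitem{Re73}
R.~C. Reilly, \emph{On the Hessian of a function and the curvatures of its graph}, Michigan Math. J. \textbf{20} (1973), 373--383.

\bibitem{Se18}
D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

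\bibitem{ShWeZh26}
F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{ShSt98}
J.~Shatah and M.~Struwe, \emph{Geometric wave equations}, Courant Lecture Notes in Mathematics \textbf{2}, 1998.

\bibitem{Sk72}
H.~Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou infini dans $\mathbb C^n$}, Bull. Soc. Math. France \textbf{100} (1972), 353--408.

\bibitem{Ta06}
T.~Tao, \emph{Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions}, Dyn. Partial Differ. Equ. \textbf{3} (2006), 93--110.

\end{thebibliography}
\end{document}
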